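\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\ii{\mathrm{i}}
\def\re{\operatorname{Re}}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\Lie{\mathcal{L}}
\def\f{\mathbf{f}}

\begin{document}

\title[Generic infinitesimal spectral rigidity]{Infinitesimal spectral rigidity of $C^\infty$-generic Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every closed manifold of dimension at least two, a $C^\infty$-generic Riemannian metric is infinitesimally spectrally rigid. More strongly, any variation of a generic metric which preserves the heat invariants to first order is a Lie derivative. Hence every smooth isospectral deformation of a generic metric is trivial to infinite order. No assumption is made on the curvature or on the geodesic flow. The proof perturbs a metric by finitely many Gaussian wave packets centered at one point, and uses the fact that the heat invariants record each triple interaction of these packets separately.
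\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}

Let $M$ be a closed $C^\infty$-manifold of dimension $n\ge2$. The space of Riemannian metrics on $M$ carries the $C^\infty$-topology, and a property is \textit{generic} if it holds on a countable intersection of open dense sets. We write $\lambda_0(g)\le\lambda_1(g)\le\cdots$ for the eigenvalues of the Laplacian $\Delta_g$ on functions.

A smooth symmetric $2$-tensor $h$ is \textit{infinitesimally isospectral} at $g$ if
\[
\lambda_k(g+\tau h)=\lambda_k(g)+o(\tau)\qquad(\tau\to0)
\]
for every $k$. Lie derivatives $\Lie_\zeta g$ have this property. If no other tensor does, $g$ is called \textit{infinitesimally spectrally rigid}.

The \textit{heat invariants} $a_j(g)$ are defined by
\begin{equation}\label{heat}
\operatorname{Tr}e^{-s\Delta_g}\sim(4\pi s)^{-n/2}\sum_{j\ge0}a_j(g)s^j\qquad(s\to0^+).
\end{equation}
The letter $D$ denotes differentiation with respect to the metric.

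\subsection{Main result}

\begin{thm}\label{main}
A generic metric $g$ on $M$ has the following property. If $h$ is a smooth symmetric $2$-tensor with $Da_j(g)[h]=0$ for all $j\ge0$, then $h=\Lie_\zeta g$ for a smooth vector field $\zeta$.
\end{thm}

\begin{cor}\label{rigid}
A generic metric on $M$ is infinitesimally spectrally rigid.
\end{cor}

\begin{proof}
Let $h$ be infinitesimally isospectral. The min-max principle gives $|\lambda_k(g+\tau h)-\lambda_k(g)|\le C|\tau|\lambda_k(g)$ for small $\tau$. By dominated convergence, the heat trace of $g+\tau h$ has zero derivative at $\tau=0$ for each $s>0$. Differentiating (\ref{heat}) gives $Da_j(g)[h]=0$ for all $j$.
\end{proof}

The rigidity of a typical metric is an old problem of inverse spectral theory; see \cite{Z} for a survey of the subject. Guillemin and Kazhdan \cite{GK} proved that negatively curved surfaces have no nontrivial isospectral deformations. This was extended to negative curvature in all dimensions by Croke and Sharafutdinov \cite{CS}, and to Anosov surfaces by Paternain, Salo and Uhlmann \cite{PSU}. These results rest on the injectivity of the X-ray transform over closed geodesics, which Ceki\'c and Lefeuvre \cite{CL} established for generic Anosov metrics. Most manifolds, including all simply connected ones, carry no Anosov metric.

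Heat invariants give rigidity of flat metrics \cite{K} and of round spheres \cite{T}, and they enter the compactness theorem of \cite{OPS}. Within the finite-dimensional space of hyperbolic surfaces, a generic point is determined by its spectrum \cite{W}. To our knowledge, Corollary \ref{rigid} was not previously known on any manifold of dimension at least three. Genericity cannot be dropped, since nontrivial isospectral deformations exist \cite{GW}, even on spheres of high dimension \cite{Go}.

Theorem \ref{main} also has consequences for actual families of metrics.

\begin{cor}\label{families}
Let $g$ be generic, and let $(g_\tau)$ be a smooth family of metrics with $g_0=g$.
\begin{itemize}
\item[(i)] Suppose that $\tau\in\R$ and that all $g_\tau$ are isospectral. Then for every $N$ there is a smooth family of diffeomorphisms $\psi_\tau$ with $\psi_\tau^*g_\tau=g+O(\tau^N)$.
\item[(ii)] Suppose that $\tau\in\R^d$, and that the derivative of the family at $0$ in any nonzero direction is not a Lie derivative of $g$. Then the metrics $g_\tau$ with $\tau$ near $0$ are pairwise non-isospectral.
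\end{itemize}
\end{cor}

\begin{proof}
(i) Suppose $\psi_\tau^*g_\tau=g+\tau^Nh+O(\tau^{N+1})$ with $N\ge1$. Then $Da_j(g)[h]=0$ for all $j$, so $h=\Lie_\zeta g$. Composing with the time $-\tau^N$ map of $\zeta$ removes this term, and we conclude by induction.

(ii) By Theorem \ref{main}, finitely many of the functions $a_j(g_\tau)$ form an immersion at $\tau=0$.
\end{proof}

\subsection{Flat deformations}

As in the rigidity theorem for the ellipse \cite{HZ}, our argument does not exclude isospectral deformations which are flat at $\tau=0$. In particular it does not answer the following question.

\begin{que}
In arbitrary dimension, is a generic metric isolated in its isospectral set modulo isometries?
\end{que}

\subsection{Structure of this paper}

The proof relies on a feature of the cubic part of the heat invariants. Suppose that a metric oscillates with three frequencies which form an acute triangle. Then the cubic part of the sequence $(a_j)_j$ has a component governed by the circumradius of that triangle, and a finite linear combination of heat invariants isolates it. This is the anomalous threshold of the triangle diagram \cite{KSW}; the cubic part of the heat trace was computed in \cite{BGVZ}. A suitable graph of frequencies has so many triangles that the resulting equations determine the variation of the background metric near a point, up to Lie derivatives. Nonlinear wave interactions are used for a different kind of inverse problem in \cite{KLU}.

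Section 2 recalls what we need about heat invariants and Lie derivatives. In Section 3 we state three lemmas and deduce Theorem \ref{main} from them. The lemmas are proved in Sections 4, 5 and 6.

\section{Preliminaries}

For the following standard facts, see \cite{BGV,G}. All derivatives are extended complex multilinearly.

\textbf{Parameters.}
The expansion (\ref{heat}) can be differentiated along smooth finite-dimensional families of metrics.

\textbf{Locality.}
We have $Da_j(g)[h]=\int_M\langle G_j(g),h\rangle$ for a tensor density $G_j(g)$. In any chart, $G_j(g)$ is a universal polynomial in the derivatives of $g$, with coefficients that are smooth functions of $g$. Each monomial cont$\text{ains}$ $2j$ derivatives in total.

\textbf{Invariance.}
For any vector field $\zeta$ and symmetric tensors $w_1,\dots,w_l$,
\begin{equation}\label{inv}
D^{l+1}a_j(g)[\Lie_\zeta g,w_1,\dots,w_l]+\sum_{i=1}^lD^la_j(g)[w_1,\dots,\Lie_\zeta w_i,\dots,w_l]=0.
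\end{equation}

\textbf{Symbols.}
Let $\delta$ be the Euclidean metric. For constant symmetric tensors $v_1,\dots,v_L$ and $\xi_1+\dots+\xi_L=0$, we define
\[
\sigma_j(\xi_1,\dots,\xi_L;v_1,\dots,v_L):=\big\langle D^{L-1}G_j(\delta)[v_1e^{\ii\xi_1\cdot y},\dots,v_{L-1}e^{\ii\xi_{L-1}\cdot y}],\,v_Le^{\ii\xi_L\cdot y}\big\rangle .
\]
This is independent of $y$, polynomial in $\xi$, and symmetric in the pairs $(\xi_i,v_i)$. Derivatives in $\xi$ are always taken along $\sum\xi_i=0$.

We also need a differential operator which recognizes Lie derivatives. Put $m:=4n+1$.

\begin{lem}\label{compat}
There is an open dense set $\mathcal I$ of metrics with the following property. For $g\in\mathcal I$ there is a linear differential operator $\mathcal C_g$ of order at most $m$ on symmetric $2$-tensors, whose kernel on smooth tensors is the space of Lie derivatives of $g$. The coefficients of $\mathcal C_g$ are smooth functions of a finite jet of $g$.
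\end{lem}

\begin{proof}
Let $S_g$ be the scalar curvature, and put
\[
I(g):=(S_g,\Delta_gS_g,\dots,\Delta_g^{2n-1}S_g):M\to\R^{2n}.
\]
Let $\mathcal I$ be the open set of metrics for which $I(g)$ is an immersion.

To see density, vary $g$ by $\phi g$, where $\phi$ is a homogeneous polynomial of degree $2i+3$ in normal coordinates at $z$. This does not change $d\Delta^{i'}S(z)$ for $i'<i$. It changes $d\Delta^iS(z)$ by $(n-1)\,d\Delta_\delta^{i+1}\phi$, which can be any covector. So $dI(g)(z)$ is a submersive function of the jet of $g$. Non-injective linear maps $\R^n\to\R^{2n}$ form a stratified set of codimension $n+1$, and Thom's transversality theorem shows that $\mathcal I$ is dense.

For $g\in\mathcal I$, write $dI=dI(g)$ and set
\[
\zeta(h):=(dI^*dI)^{-1}dI^*\big(DI(g)[h]\big),\qquad \mathcal C_gh:=h-\Lie_{\zeta(h)}g .
\]
Naturality gives $DI(g)[\Lie_\zeta g]=dI(\zeta)$, hence $\zeta(\Lie_\zeta g)=\zeta$. The lemma follows.
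\end{proof}

\section{Proof of Theorem \ref{main} modulo lemmas}

\subsection{Statements of lemmas}

Let $p_1,p_2,p_3\in\R^n$ be non-collinear, with indices $l\in\Z/3$. We write $o$ for the circumcenter and $\rho=\rho(p_1,p_2,p_3)$ for the squared circumradius, and we set
\[
k_l:=p_{l+1}-p_l,\qquad d_l:=\frac{p_l+p_{l+1}}2-o,\qquad N_l:=\nabla_{p_l}\rho,\qquad \nu_l:=\frac{N_{l+1}-N_l}3 .
\]
Since $\sum N_l=0$, all vectors $X_1,X_2,X_3$ satisfy
\begin{equation}\label{nuN}
\sum_l\nu_l\cdot(X_{l+1}-X_l)=\sum_lN_l\cdot X_l .
\end{equation}
For a symmetric tensor $v$ and vectors $d\perp k$, put
\[
V(k,d;v):=v(d,d)+\tfrac14\big(|k|^2\tr v-v(k,k)\big),\qquad V_l(v):=V(k_l,d_l;v).
\]
Note that $V(k,d;k\odot\eta)=0$, where $k\odot\eta:=k\otimes\eta+\eta\otimes k$.

The first lemma isolates one triangle. It regards each symbol $\sigma=(\sigma_j)_{j\ge0}$ as a sequence.

\begin{lem}\label{symbols}
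Let $p_1p_2p_3$ be an acute triangle. There are a vector space $\mathcal S$ of complex sequences and linear functionals $\chi^0,\chi^1$ on $\mathcal S$ with the following properties.
\begin{itemize}
\item[(a)] $\mathcal S$ is closed under complex conjugation, and $\chi^0,\chi^1$ commute with it. Finitely supported sequences lie in $\mathcal S$ and are annihilated by $\chi^0,\chi^1$.
\item[(b)] Let $k+k'+k''=0$, and suppose that $4\rho\notin\{|k|^2,|k'|^2,|k''|^2\}$. Then every $\xi$-derivative of a symbol at $(k,-k,0,\dots,0)$ or at $(k,k',k'',0,\dots,0)$ lies in $\mathcal S$. In the first case it is annihilated by $\chi^0,\chi^1$. The same holds in the second case, unless $k,k',k''$ are the sides of an acute triangle with squared circumradius $\rho$.
\item[(c)] Let $\sigma=\sigma(k_1,k_2,k_3;v_1,v_2,v_3)$ and $\Pi=V_1(v_1)V_2(v_2)V_3(v_3)$. Let $\partial_q$ be the $\xi$-derivative in a direction $(q_1,q_2,q_3)$ with $\sum q_l=0$. Then
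\begin{gather*}
\chi^0(\sigma)=\Pi,\qquad\chi^1(\sigma)=0,\qquad\chi^1(\partial_q\sigma)=\Pi\sum_l\nu_l\cdot q_l,\\
\chi^1\big(\sigma(k_1,k_2,k_3,0;v_1,v_2,v_3,H)\big)=-\tfrac12\Pi\sum_lN_l\cdot Hp_l .
\end{gather*}
\end{itemize}
\end{lem}

Next we choose the frequencies. Fix open balls $\mathsf B_1,\mathsf B_2,\mathsf B_3\subset\R^n$ of radius $10^{-3}$ about the vertices of an equilateral triangle of side $1$. Let $\mathfrak M$ be the set of monomials in $x_1,\dots,x_n$ with coefficient in $\{\pm1,\pm\ii\}$.

A \textit{frequency graph} is a countable graph whose vertices are points of the three balls. Each edge $e=ab$ runs from a vertex $a\in\mathsf B_l$ to a vertex $b\in\mathsf B_{l+1}$ for some $l$, called its \textit{type}. The edge carries:
\begin{itemize}
\item the frequency $k_e:=b-a$;
\item a label $f_e\in\mathfrak M$;
\item a real symmetric tensor $P_e\ne0$ with $P_ek_e=0$.
\end{itemize}
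A \textit{triangle} $T$ of the graph is a cycle of three edges $e_1,e_2,e_3$, indexed by type. It is acute, and we write $\rho_T,\mathcal S_T,\chi_T^\mu$ for the associated objects. We call $T$ \textit{regular} if $V_l(P_{e_l})\ne0$ for all $l$. We call it an \textit{ear} on $e_l$ if $V_l(P_{e_l})=0$ and the other two of these numbers are nonzero.

\begin{lem}\label{graph}
There is a frequency graph with the following properties.
\begin{itemize}
\item[(G1)] The frequencies are distinct. If $e,e'$ have different types, and $\rho(0,k_e,k_e+k_{e'})=\rho_T$ for a triangle $T$, then $e$ and $e'$ are edges of $T$.
\item[(G2)] Let $S$ be a finite set of vertices outside $\mathsf B_l$, with an element of $\mathfrak M$ assigned to each. Consider the vertices $c\in\mathsf B_l$ which are joined to all of $S$ by edges with the assigned labels, and which form only regular triangles with pairs from $S$. These vertices are dense in $\mathsf B_l$.
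\item[(G3)] Let $e$ be an edge of type $l$, let $f\in\mathfrak M$, and let $v$ be a real symmetric tensor. Suppose that $V_l(v)=0$ for every ear on $e$ whose other two labels have product $f$. Then $v\in\R P_e+k_e\odot\R^n$.
\end{itemize}
\end{lem}

We fix such a graph, and put $E(x):=e^{-|x|^2/2}$ and $b_e:=f_eE$.

A \textit{formal function} $\ph$ is an arbitrary complex linear functional on $\C[x]E^3$. We write its values as $\int\ph fE^3$ and call them \textit{moments}. Formal functions can be differentiated and multiplied by polynomials, by duality. We use three elementary facts.
\begin{itemize}
\item A formal function is determined by the numbers $\re\int\ph fE^3$, $f\in\mathfrak M$.
\item Any finite set of its moments is realized by a polynomial.
\item If $\nabla\ph=0$ then $\ph$ is a constant, as one sees by testing against Hermite functions.
\end{itemize}
For a vector $Z$ of formal functions, $\nabla Z$ is the matrix defined by $(\nabla Z)p=\nabla(Z\cdot p)$.

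Let $\mathcal U$ be the space of all $U=((u_e)_e,H)$, where $H$ is a symmetric tensor of formal functions and each $u_e$ is such a tensor times $E$. For a triangle with vertices $p_l\in\mathsf B_l$, put $\mathfrak b_l:=V_l(P_{e_l})b_{e_l}$ and $\mathfrak u_l:=V_l(u_{e_l})$. Let a prime denote the first variation of a trilinear expression in $(\mathfrak b_1,\mathfrak b_2,\mathfrak b_3)$ in the direction $(\mathfrak u_1,\mathfrak u_2,\mathfrak u_3)$. The \textit{model equations} of the triangle are
\begin{gather}
\re\Big(\int\mathfrak b_1\mathfrak b_2\mathfrak b_3\Big)'=0,\label{eq0}\\
\re\sum_l\bigg(-\ii\,\nu_l\cdot\Big(\int(\nabla\mathfrak b_l)\mathfrak b_{l+1}\mathfrak b_{l+2}\Big)'-\frac12N_l\cdot\int Hp_l\,\mathfrak b_1\mathfrak b_2\mathfrak b_3\bigg)=0.\label{eq1}
\end{gather}

\begin{lem}\label{model}
Suppose that $U\in\mathcal U$ satisfies the model equations of every triangle. Then there are constants $\alpha_a\in\C$ and $Y\in\C^n$, and vectors $Z,\eta_e$ of formal functions, such that for every edge $e=ab$,
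\begin{equation}\label{trivial}
\begin{split}
u_e&=\big(Y\cdot\nabla b_e+(\alpha_b-\alpha_a+\ii k_e\cdot Z)b_e\big)P_e+(k_e\odot\eta_e)E,\\
H&=\nabla Z+(\nabla Z)^T .
\end{split}
\end{equation}
\end{lem}

\subsection{Proof of Theorem \ref{main} assuming Proposition \ref{key}}

Norms are taken with respect to an auxiliary metric. Let $\mathcal K$ be the closure in $C^{m+1}$ of the unit ball of $C^{m+2}$ symmetric tensors. It is compact. Put
\[
\mathcal K(g):=\{h\in\mathcal K\mid Da_j(g)[h]=0\ \text{for all }j\}.
\]

\begin{prop}\label{key}
Let $g_0\in\mathcal I$, $z\in M$ and $\theta>0$. Every neighborhood of $g_0$ contains a metric $g\in\mathcal I$ such that $|\mathcal C_gh(z)|<\theta$ for all $h\in\mathcal K(g)$.
\end{prop}

Let $\mathcal O(z,\theta)$ be the set of $g\in\mathcal I$ which satisfy this conclusion. It is dense by the proposition. It is open because $\mathcal K$ is compact, and $Da_j(g)[h]$ and $\mathcal C_gh(z)$ are continuous in $(g,h)$.

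Take $g$ in the intersection of the sets $\mathcal O(z,1/i)$, where $i\ge1$ and $z$ runs over a countable dense subset of $M$. If $h$ is as in Theorem \ref{main}, a nonzero multiple of $h$ lies in $\mathcal K(g)$. Hence $\mathcal C_gh=0$, and $h$ is a Lie derivative by Lemma \ref{compat}. \qed

\subsection{Proof of Proposition \ref{key}}

Let $y$ be normal coordinates of $g_0$ at $z$, and write $y=\ep x$. A \textit{packet} of frequency $k$ and amplitude $F$ is the tensor
\[
F(y/\ep)\,e^{\ii k\cdot y/\ep^2},
\]
multiplied by a fixed cutoff function equal to $1$ near $z$. Here $F$ is a polynomial symmetric tensor times $E$, so the cutoff only causes errors $O(\ep^\infty)$. Let $w_e$ be the packet of frequency $k_e$ and amplitude $b_eP_e$.

\textbf{Step 1.} \textit{Interaction of packets.}
Let $w_1,\dots,w_l$ be packets with frequencies $\kappa_1,\dots,\kappa_l$, where $l\ge1$, and let $\kappa$ be the sum of the frequencies. We claim that for each $j$,
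\begin{equation}\label{exp}
\ep^{4j}D^lG_j(g_0)[w_1,\dots,w_l](\ep x)\sim e^{\ii\kappa\cdot x/\ep}\sum_{i\ge0}\ep^iR_{j,i}(x)E(x)^l ,
\end{equation}
with remainders estimated in $L^1(dx)$. The $R_{j,i}$ are polynomials whose degree is bounded independently of $j$. Each coefficient of $R_{j,i}$, as a sequence in $j$, is a finite linear combination of $\xi$-derivatives of symbols at points $(\kappa_1,\dots,\kappa_l,0,\dots,0,-\kappa)$.

Indeed, by locality, multiplying $G_j$ by $\ep^{4j}$ replaces every $\partial_y$ with $\ep^2\partial_y$. Expand $G_j$ about $\delta$, and expand $g_0-\delta=O(|y|^2)$ in its Taylor series in $y=\ep x$. Each factor of $g_0-\delta$ is an argument of frequency zero and costs at least $\ep^2$. On an argument of frequency $k$, the operator $-\ii\ep^2\partial_y$ acts on the amplitude as $k-\ii\ep\nabla_x$. Taylor's formula for the symbols now gives the claim. It also shows that $R_{j,0}$ and $R_{j,1}$ are the same as for the Euclidean metric.

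We record the following consequence.
\begin{quote}
$(*)$ Let $T$ be a triangle of the graph, and let all $\kappa_i$ be of the form $\pm k_e$. Suppose that $l\le2$, or that $l=3$ and $\kappa=0$. Then the coefficient sequences in (\ref{exp}) lie in $\mathcal S_T$. They are annihilated by $\chi_T^0,\chi^1_T$, unless $l\ge2$ and the $\kappa_i$ are, up to a common sign, the frequencies of distinct edges of $T$.
\end{quote}
To prove $(*)$, note that the vectors $\pm k_e$ lie close to the vertices of a regular hexagon of radius $1$. Thus $4\rho_T$ is close to $4/3$, whereas $|\kappa_1|^2$, $|\kappa_2|^2$ and $|\kappa_1+\kappa_2|^2$ are close to $0$, $1$, $3$ or $4$. So Lemma \ref{symbols}(b) applies.

Consider the triangle with sides $\kappa_1,\kappa_2,-\kappa_1-\kappa_2$. If the angle between $\kappa_1$ and $\kappa_2$ is close to $0$ or $\pi/3$, it is not acute. If the angle is close to $\pi$ and the triangle is acute, its circumdisc is its smallest enclosing disc, so its squared circumradius is close to $1/4$. In the remaining case $(\kappa_1,\kappa_2)=\pm(k_e,k_{e'})$ with $e,e'$ of different types, and $(*)$ follows from (G1).

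\textbf{Step 2.} \textit{The formal equations and their trivial solutions.}
Let $T$ be a triangle. First let $U\in\mathcal U$ be polynomial, and let $\tilde u_e$ be the packet of frequency $k_e$ and amplitude $u_e$. Consider
\begin{multline}\label{W}
\ep^{4j-n}\Big(\sum_lD^3a_j(g_0)[\tilde u_{e_l},w_{e_{l+1}},w_{e_{l+2}}]\\
+D^4a_j(g_0)[\ep H(y/\ep),w_{e_1},w_{e_2},w_{e_3}]\Big).
\end{multline}
Apply (\ref{exp}) to the arguments $w_e$. The oscillating factors cancel, so (\ref{W}) has an asymptotic power series $W_j^T(U)$ in $\ep$. Each coefficient is a finite linear combination of moments of $U$. The series is therefore defined for all $U\in\mathcal U$.

Call a real linear functional on $\mathcal U$ \textit{finite} if it depends on finitely many moments. Applying $\chi_T^\mu$ to each coefficient, we define
\[
B^{T,\mu}(U):=\ep^{-\mu}\re\chi^\mu_T\big((W_j^T(U))_j\big)\qquad(\mu=0,1).
\]
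By Lemma \ref{symbols}(c), no negative power of $\ep$ occurs, so these are power series of finite functionals. By the same formulas, the constant terms of $B^{T,0}$ and $B^{T,1}$ are the left sides of (\ref{eq0}) and (\ref{eq1}). For $\mu=1$, the direction $q_l$ in Lemma \ref{symbols}(c) stands for $-\ii\nabla$ acting on the $l$-th amplitude.

Next we extend (\ref{trivial}) to all orders. For $\Theta=(\alpha,Y,Z,\eta)$ with $Z$ and $\eta_e$ polynomial, define complex vector fields near $z$ by
\[
\zeta:=\ep Y+\ep^2Z(y/\ep),\qquad\tilde\eta_e:=-\ii\ep^2(\eta_eE)(y/\ep)e^{\ii k_e\cdot y/\ep^2}.
\]
Define $u_e$ and $H$ by
\begin{align*}
u_e(y/\ep)e^{\ii k_e\cdot y/\ep^2}&=\Lie_\zeta w_e+(\alpha_b-\alpha_a-\ii\ep^{-1}k_e\cdot Y)w_e+\Lie_{\tilde\eta_e}g_0,\\
\ep H(y/\ep)&=\Lie_\zeta g_0 .
\end{align*}
The two terms of order $\ep^{-1}$ cancel. Expanding $g_0$ in its Taylor series, we obtain a power series $A\Theta$ with coefficients in $\mathcal U$, whose constant term $A_0\Theta$ is (\ref{trivial}). Its coefficients are differential operators with polynomial coefficients, so $A\Theta$ is also defined for formal $Z$ and $\eta_e$.

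We claim that
\begin{equation}\label{BA}
B^{T,\mu}\circ A=0 .
\end{equation}
Each coefficient involves finitely many moments, so we may take $\Theta$ polynomial. The terms containing $\Lie_\zeta$ cancel in (\ref{W}) by (\ref{inv}). The scalar multiples of $w_e$ cancel because the scalars sum to zero around $T$. Finally, (\ref{inv}) gives
\begin{multline*}
D^3a_j(g_0)[\Lie_{\tilde\eta_{e_1}}g_0,w_{e_2},w_{e_3}]\\
=-\int\langle DG_j(g_0)[w_{e_3}],\Lie_{\tilde\eta_{e_1}}w_{e_2}\rangle-\int\langle DG_j(g_0)[w_{e_2}],\Lie_{\tilde\eta_{e_1}}w_{e_3}\rangle .
\end{multline*}
After multiplication by $\ep^{4j-n}$, the coefficients of the right side are annihilated by $\chi^\mu_T$, by $(*)$ with $l=1$. The other two edges are treated in the same way. This proves (\ref{BA}).

\textbf{Step 3.} \textit{Elimination of the amplitudes.}
For $1\le p,q\le n$, let $\ell^{pq}$ be the power series of finite functionals obtained from
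\[
U\mapsto\re\,\ep^m\int\big(\mathcal C_{g_0}[H(\,\cdot\,/\ep)]\big)_{pq}(\ep x)\,E(x)^3\,dx
\]
by expanding the coefficients of $\mathcal C_{g_0}$ at $z$. Since $\mathcal C_{g_0}$ annihilates Lie derivatives, $\ell^{pq}\circ A=0$.

Let $\ell$ be any power series of finite functionals with $\ell\circ A=0$. Its constant term $\ell_0$ vanishes on the image of $A_0$. By Lemma \ref{model}, it therefore vanishes on the common kernel of the constant terms of the $B^{T,\mu}$. Now $\mathcal U$ is the full algebraic dual of the space of finite functionals. It follows that $\ell_0$ is a finite linear combination of these constant terms.

Subtract the corresponding combination of the $B^{T,\mu}$ from $\ell$, and divide by $\ep$. By (\ref{BA}) the result again annihilates $A$, so we can repeat. For every $K$ we obtain a finite set $\mathcal T$ of triangles and real polynomials $\pi^{pq}_{T,\mu}$ with
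\begin{equation}\label{elim}
\ell^{pq}\equiv\sum_{T\in\mathcal T}\sum_{\mu=0,1}\pi^{pq}_{T,\mu}(\ep)B^{T,\mu}\pmod{\ep^K}.
\end{equation}

\textbf{Step 4.} \textit{The perturbation.}
Choose $r$ so that the given neighborhood contains a $C^r$-neighborhood of $g_0$ inside $\mathcal I$, and so that the coefficients of $\mathcal C_g$ depend on the $r$-jet of $g$. Fix integers
\[
N>\max\{2r,\,n+m\},\qquad K:=2N+m+1,\qquad j_0\ge(3N+n+m+1)/4 .
\]
Take $\mathcal T$ as in (\ref{elim}), and put
\[
t:=\ep^N,\qquad w:=\sum_e(w_e+\overline{w_e}),\qquad g:=g_0+tw,
\]
where $e$ runs over the edges of the triangles in $\mathcal T$. Then $\|g-g_0\|_{C^r}=O(\ep^{N-2r})$, which tends to $0$.

Let $h\in\mathcal K(g)$. All estimates below are uniform in $h$. Let $\hat h$ be $h$ multiplied by a cutoff function supported in the chart and equal to $1$ on the support of the packets. Define $U_h\in\mathcal U$ by
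\[
u_e(x):=t^{-1}\hat h(\ep x)e^{-\ii k_e\cdot x/\ep},\qquad H(x):=\ep^{-1}\hat h(\ep x).
\]
Each moment of $U_h$ is $O(t^{-1})$. We write $[\,\cdot\,]$ for the truncation of a power series below order $K$, evaluated at the present value of $\ep$.

Fix $T\in\mathcal T$ and $\mu\in\{0,1\}$. Consider the coefficient sequences in $(*)$ of order $i\le K$, for packets occurring in $w$. They span a finite-dimensional subspace of $\mathcal S_T$ which is closed under conjugation. By Lemma \ref{symbols}(a), $\chi_T^\mu$ annihilates every sequence that vanishes for $j\ge j_0$. Hence on this subspace
\[
\chi^\mu_T(\sigma)=\sum_{j\ge j_0}c_j\sigma_j
\]
for finitely many real numbers $c_j$, which do not depend on $\ep$.

All derivatives $(\ep^2\partial_y)^\gamma w$ are bounded, so Taylor's formula gives
\[
0=Da_j(g)[h]=\sum_{l=0}^3\frac{t^l}{l!}D^{l+1}a_j(g_0)[h,w,\dots,w]+O(t^4\ep^{-4j}).
\]
Multiply by $c_jt^{-3}\ep^{4j-n}$, sum over $j$, and expand $w$ into packets. The terms are as follows.
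\begin{itemize}
\item The term $l=0$ is $O(t^{-3}\ep^{4j_0-n})$, and the Taylor remainder is $O(t\ep^{-n})$.
\item The terms annihilated in $(*)$ contribute $O(t^{-2}\ep^K)$.
\item A term with $l=3$ and $\kappa\ne0$ is, up to $O(\ep^K)$, a combination with bounded coefficients of integrals
\[
\int\langle\hat h(\ep x),R(x)\rangle E^3e^{\ii\kappa\cdot x/\ep}dx
\]
with $R$ a fixed polynomial. After $m+1$ integrations by parts, these are $O(\ep^{m+1})$.
\item The remaining terms come from two or three distinct edges of $T$, and from their complex conjugates. Comparing with (\ref{W}), their sum is $2\ep^\mu[B^{T,\mu}](U_h)+O(t^{-1}\ep^K)$.
\end{itemize}
By the choice of $N,K,j_0$, all the error terms are $O(\ep^{m+1})$. Therefore $[B^{T,\mu}](U_h)=O(\ep^m)$, and (\ref{elim}) yields
\[
[\ell^{pq}](U_h)=O(\ep^m)+O(t^{-1}\ep^K)=O(\ep^m).
\]
On the other hand, $h$ is bounded in $C^{m+1}$, so the definition of $\ell^{pq}$ gives
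\[
[\ell^{pq}](U_h)=\ep^{m-1}(\mathcal C_{g_0}h)_{pq}(z)\int E^3\,dx+O(\ep^m).
\]
Thus $\mathcal C_{g_0}h(z)=O(\ep)$. The coefficients of $\mathcal C_g$ converge to those of $\mathcal C_{g_0}$, so $|\mathcal C_gh(z)|<\theta$ for all $h\in\mathcal K(g)$ once $\ep$ is small. \qed

\section{Proof of Lemma \ref{symbols}}

\textbf{Step 1.} \textit{A generating function for the symbols.}
Conjugation by $\psi=(\det g)^{1/4}$ turns $\Delta_g$ into
\[
-\partial_pg^{pq}\partial_q+\psi^{-1}\partial_p(g^{pq}\partial_q\psi).
\]
Its first variation at $\delta$ in the direction $ve^{\ii k\cdot y}$ sends $e^{\ii(d-k/2)\cdot y}$ to
\[
-\Big(v(d+k/2,d-k/2)+\tfrac14|k|^2\tr v\Big)e^{\ii(d+k/2)\cdot y}.
\]
For $d\perp k$ the coefficient is $-V(k,d;v)$. The higher variations likewise shift frequencies, with coefficients that are homogeneous quadratic polynomials in the frequencies.

Take $\xi_i\in\Z^n$, and differentiate the heat trace of $\R^n/2\pi\Z^n$ in the directions $v_ie^{\ii\xi_i\cdot y}$. By Duhamel's formula, the result is a sum over the partitions of $\{1,\dots,L\}$ into cyclically ordered groups. Consider a partition into $J$ groups. Let $z_1,\dots,z_J\in\Z^n$ be points whose successive differences are the total frequencies of the groups. The contribution of this partition is
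\[
(-s)^J\int_{\Sigma_J}\sum_{p\in\Z^n}\Phi(p,\xi)\exp\Big(-s\sum_a\omega_a|p+z_a|^2\Big)d\omega .
\]
Here $\Sigma_J=\{\omega_a\ge0,\ \sum\omega_a=1\}$, and $\Phi$ is the product of the $J$ quadratic coefficients.

Put $\bar z:=\sum\omega_az_a$ and $Q(\omega):=\sum\omega_a|z_a-\bar z|^2$. The exponent equals $-s(|p+\bar z|^2+Q)$. By Poisson summation, we may replace the sum over $p$ by an integral, with an error $O(s^\infty)$. Evaluating the Gaussian integral, we find that $\sum_j\sigma_js^j$ is the sum over the partitions of the terms
\begin{equation}\label{gen}
\int_{\Sigma_J}\Psi(s,\omega,\xi)e^{-sQ(\omega)}d\omega .
\end{equation}
Here $\Psi$ is a polynomial, of degree at most $J$ in $s$, and its coefficient of $s^J$ is $(-1)^J\Phi(-\bar z,\xi)$. At each order in $s$ both sides are polynomials in $\xi$, so the formula holds for all real $\xi$. By a linear change of coordinates it holds at any constant metric, with $Q$ computed in the dual norm.

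\textbf{Step 2.} \textit{Proof of (a) and (b).}
Let $\mathcal S$ consist of the sequences for which $\sum\sigma_js^j$ is the Laplace transform of a compactly supported distribution on $\R$ of the following kind. Near $\rho$, it is the sum of a finite combination of derivatives of the Dirac mass $\delta_\rho$ and a function which is smooth up to $\rho$ from each side. The distribution is determined by the sequence.

Let $\chi^\mu$ be the coefficient of $\delta_\rho^{(2+\mu)}$, times a nonzero real constant chosen in Step 3. Finitely supported sequences correspond to distributions supported at $0$, so (a) holds.

At the points listed in (b), a $\xi$-derivative of (\ref{gen}) is a finite sum of terms $s^i\int R(\omega)e^{-sQ}d\omega$ with $R$ a polynomial. The $z_a$ take at most three distinct values, whose differences are among $\pm k,\pm k',\pm k''$. In the first case of (b) they take at most two values. Merging the coordinates $\omega_a$ of coincident points preserves polynomial densities. So we may assume that the $z_a$ are distinct and that $J\le3$.

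Such a term is the Laplace transform of the $i$-th derivative of $Q_*(R\,d\omega)$. This push-forward is smooth away from the critical values of $Q$ on the open faces of $\Sigma_J$. At a critical point, the points $z_a$ of the face are equidistant from $\bar z$. Hence the possible critical values are $0$, the numbers $|z_a-z_b|^2/4$, and, for an acute triangle, the squared circumradius.

In the last case $Q$ is a quadratic function on a two-dimensional simplex, with a nondegenerate interior maximum at a point $\omega_*$, where $\bar z$ is the circumcenter. Near the maximum value, the push-forward is a polynomial on the left and zero on the right. Its left limit is $cR(\omega_*)$, where $c>0$ depends only on the triangle. This proves (b).

\textbf{Step 3.} \textit{Proof of (c).}
For the given triangle and $i\ge1$, Step 2 shows that the most singular term of $s^i\int Re^{-sQ}d\omega$ at $\rho$ is $-cR(\omega_*)\delta_\rho^{(i-1)}$.

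Only the two partitions with $J=3$ contribute. They correspond to the triangle and to its image under $-1$. Since $V(k,d;v)$ is even in $k$ and in $d$, the coefficient of $s^3$ in $\Psi$ equals $\Pi$ at $\omega_*$ for both. Thus $\sigma$ has leading singularity $-2c\Pi\delta_\rho''$.

Now differentiate once in $\xi$ or in the constant metric. A term of degree four in $s$ arises only from $e^{-sQ}$. Its leading singularity is $2c\Pi\,\dot Q(\omega_*)\delta_\rho'''$, where the dot denotes the derivative. Since $\rho=\max Q$, we have $\dot Q(\omega_*)=\dot\rho$. In particular $N_l=2\omega_{*,l}(p_l-o)$.

For the derivative $\partial_q$, (\ref{nuN}) gives $\dot\rho=\sum\nu_l\cdot q_l$. The four-argument symbol in (c) is the derivative of $\sigma$ with respect to the constant metric in the direction $H$. In that case
\[
\dot\rho=-\sum_l\omega_{*,l}H(p_l-o,p_l-o)=-\tfrac12\sum_lN_l\cdot Hp_l .
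\]
Normalizing $\chi^0$ by $-1/(2c)$ and $\chi^1$ by $1/(2c)$ gives (c). \qed

\section{Proof of Lemma \ref{graph}}

We add one vertex at a time. Note that (G3) is automatic when $n=2$, since then $\R P_e+k_e\odot\R^2$ is the space of all symmetric tensors.

\textbf{Step 1.} \textit{The tensors $P_e$.}
If $n=2$, let $P_e$ be the orthogonal projection onto $k_e^\perp$. Then every triangle is regular.

Let $n\ge3$, let $e=ab$ be an edge, and let $\mathsf B$ be the ball containing neither end. For $c$ off the line $ab$ with the angle $acb$ acute, let $d(c)$ be the vector from the circumcenter of $abc$ to the midpoint of $ab$. This is a real analytic submersion onto $k_e^\perp\setminus\{0\}$. Its fibers are the major arcs of the circles through $a$ and $b$.

We shall choose $P_e$ nondegenerate on $k_e^\perp$, with nonzero trace, and such that
\[
X_e:=\{c\in\mathsf B\mid V(k_e,d(c);P_e)=0\}
\]
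is nonempty. At the same time we can make $V(k_e,d;P_e)\ne0$ for finitely many prescribed $d$.

Indeed, on tensors on $k_e^\perp$, the functional $V(k_e,d;\cdot)$ is the pairing with the positive definite tensor $d\otimes d+\frac14|k_e|^2\mathrm{Id}$. For $d\ne0$ it is not proportional to the trace, and two such functionals are proportional only if the vectors $d$ agree up to sign. So it suffices to take a generic $c_0\in\mathsf B$, and then a generic $P_e$ in the kernel of $V(k_e,d(c_0);\cdot)$.

Such a $P_e$ is indefinite. Therefore
\[
\mathcal Q_e:=\{d\in k_e^\perp\mid P_e(d,d)=-\tfrac14|k_e|^2\tr P_e\}
\]
is a smooth irreducible quadric whose components are unbounded. The preimage of each component under $d(\cdot)$ is a connected real analytic hypersurface. As $|d|\to\infty$, the major arcs accumulate on the two rays of the line $ab$ outside the segment. Consequently, a polynomial vanishing on a nonempty open subset of $X_e$ vanishes on these two rays.

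\textbf{Step 2.} \textit{Circumradii.}
Let $e=ab$ be an edge, and let $X$ be a nonempty open subset of $\mathsf B$ or, if $n\ge3$, of $X_e$. Let $p\ne q$ be points of $\R^n$. We claim that $\rho(p,q,\cdot)$ is not constant on $X$, and that it agrees with $\rho(a,b,\cdot)$ on $X$ only if $\{p,q\}=\{a,b\}$.

We use the formula
\[
4\rho(p,q,c)\dist(c,pq)^2=|c-p|^2|c-q|^2,
\]
where $pq$ denotes the line. Polynomial identities on $X$ persist on the two rays. If $\rho(p,q,\cdot)$ were constant, a quartic would equal a quadratic along a ray, which is impossible.

If the two functions agree on $X$, then
\[
|c-p|^2|c-q|^2\dist(c,ab)^2=|c-a|^2|c-b|^2\dist(c,pq)^2
\]
there. Restricting to the rays shows that the lines $pq$ and $ab$ coincide. We may then cancel the distances on $X$. Restricting to the rays once more gives $\{p,q\}=\{a,b\}$.

\textbf{Step 3.} \textit{Adding a vertex.}
Suppose that a finite graph satisfies (G1). We use two operations.
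\begin{itemize}
\item[(I)] Choose $c$ in a prescribed open subset of $\mathsf B_l$. Join it, with prescribed labels, to a prescribed finite set of vertices outside $\mathsf B_l$.
\item[(II)] For $n\ge3$, an edge $e$ and $f\in\mathfrak M$, choose $c$ in a prescribed open subset of $X_e$. Join it only to the two ends of $e$, with labels $f$ and $1$.
\end{itemize}
We check that (G1) is preserved when $c$ avoids a closed nowhere dense set. Excluding finitely many points keeps the vertices distinct and the frequencies distinct.

Consider two edges $e',e''$ of different types, at least one of them new. Then $\rho(0,k_{e'},k_{e'}+k_{e''})=\rho(p,q,c)$ for points $p,q$ independent of $c$. If both edges are new, $p$ and $q$ are their old ends. If only $e'$ is new, then $p$ is its old end and $q-p=\pm k_{e''}$. In both cases, if $abc$ is a new triangle and $\{p,q\}=\{a,b\}$, then $e'$ and $e''$ are edges of $abc$.

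Thus every new violation of (G1) is an equation in $c$ of one of the two kinds considered in Step 2. There are finitely many such equations, and each defines a closed nowhere dense set.

In operation (I) we also keep $c$ off the hypersurfaces $X_e$ of the old edges. After choosing $c$, we choose the tensors of the new edges as in Step 1, so that their values $V_l$ in the new triangles are nonzero. Then (I) creates only regular triangles, and (II) creates one ear on $e$.

\textbf{Step 4.} \textit{The infinite graph.}
Take the prescribed open sets from countable bases. At each stage only countably many operations are possible, so we can schedule them in such a way that each is eventually performed. The resulting graph satisfies (G1) and (G2).

For (G3), let $n\ge3$. After subtracting an element of $k_e\odot\R^n$, we may assume $vk_e=0$. The ears in question have their third vertices dense in $X_e$. So the polynomial $v(d,d)+\frac14|k_e|^2\tr v$ vanishes on an open piece of the irreducible quadric $\mathcal Q_e$. It is therefore a multiple of the equation of $\mathcal Q_e$, and $v\in\R P_e$. \qed

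\section{Proof of Lemma \ref{model}}

For $\f=(f_1,f_2,f_3)\in\mathfrak M^3$, let $\Gamma_\f$ be the subgraph which has all the vertices and, for each $l$, the edges of type $l$ with label $f_l$. We first establish two properties of these graphs.

\begin{lem}\label{sub}
\begin{itemize}
\item[(i)] Suppose that a real function on the edges of $\Gamma_\f$ has sum zero around every regular triangle. Then it has the form $ab\mapsto\pi(b)-\pi(a)$.
\item[(ii)] Suppose that vectors $\beta_a\in\R^n$ satisfy $\sum_lN_l\cdot\beta_{p_l}=0$ for every regular triangle $p_1p_2p_3$ of $\Gamma_\f$. Then $\beta_a=\Omega a+\tau$ for all vertices $a$, with $\Omega$ skew-symmetric and $\tau\in\R^n$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By (G2), $\Gamma_\f$ is connected. We show that every cycle is an integer combination of regular triangles.

Suppose that a cycle contains a path $x,c,x'$ with $c\in\mathsf B_3$. If $x$ and $x'$ lie in the same ball, (G2) gives a vertex $x''$ of the remaining ball joined to all three. Modulo two regular triangles, we may replace $c$ by $x''$. If $x$ and $x'$ lie in different balls, we first insert between $x$ and $c$ a common neighbor from the ball of $x'$, which brings us to the previous case.

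In this way we remove all the vertices in $\mathsf B_3$. By (G2), the remaining cycle bounds a cone of regular triangles with apex in $\mathsf B_3$.

(ii) We first show that every edge $ab$ of $\Gamma_\f$ satisfies
\begin{equation}\label{bar}
(\beta_a-\beta_b)\cdot(a-b)=0 .
\end{equation}
We may assume that $ab$ has type $1$. Choose $c_*\in\R^n$ such that $abc_*$ has a right angle at $c_*$.

By (G2), the edges $a'b'$ of type $1$ are dense in $\mathsf B_1\times\mathsf B_2$. Since $\rho$ is a rational function, the vectors $\nabla_c\rho(a',b',c_*)$ for these edges span the same space as those for all pairs $a',b'$ not collinear with $c_*$. That space is nonzero and rotation invariant, so it is $\R^n$. Choose edges $a_1b_1,\dots,a_nb_n$ which give a basis, and put $a_0b_0:=ab$.

Consider the square matrix with rows
\[
\big(\nabla_c\rho,\ \ \nabla_{a_i}\rho\cdot\beta_{a_i}+\nabla_{b_i}\rho\cdot\beta_{b_i}\big)(a_i,b_i,c)\qquad(0\le i\le n).
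\]
By (G2), it annihilates $(\beta_c,1)$ for a dense set of vertices $c\in\mathsf B_3$. Its determinant is rational in $c$, so it vanishes at $c_*$.

Now $\rho(a,b,c)\ge|a-b|^2/4$ for all triangles, with equality for $abc_*$. Hence the two sides have the same differential there, and the row $i=0$ at $c_*$ is $(0,\frac12(\beta_a-\beta_b)\cdot(a-b))$. This proves (\ref{bar}).

Next take any finite affine dependence $\sum\mu_a=0$, $\sum\mu_aa=0$ among vertices in $\mathsf B_1\cup\mathsf B_2$. For a common neighbor $c\in\mathsf B_3$, sum the equations $(\beta_c-\beta_a)\cdot(c-a)=0$ with weights $\mu_a$. This gives $\sum\mu_a\beta_a\cdot(c-a)=0$. Such $c$ are dense in $\mathsf B_3$, so
\[
\sum\mu_a\beta_a=0,\qquad\sum\mu_a\beta_a\cdot a=0 .
\]
By the first identity, $\beta_a=\Omega a+\tau$ on the vertices in $\mathsf B_1\cup\mathsf B_2$. By the second, $a\cdot\Omega a$ is affine on a dense subset of a ball, so $\Omega$ is skew-symmetric. The same argument applies to $\mathsf B_2\cup\mathsf B_3$, and the two affine maps agree on $\mathsf B_2$.
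\end{proof}

Now let $U$ satisfy the model equations.

\textbf{Step 1.} \textit{Reduction to scalar amplitudes.}
Let $e$ have type $l$. For an ear on $e$ whose other labels have product $f$, equation (\ref{eq0}) says that $V_l(\re\int u_efE^2)=0$. By (G3), applied to every $f\in\mathfrak M$,
\[
u_e=\ph_eEP_e+(k_e\odot\eta_e)E
\]
for a formal function $\ph_e$ and a formal vector $\eta_e$. The second term does not enter the model equations.

From now on we use only regular triangles, and we divide their equations by $\prod V_l(P_{e_l})$. Thus (\ref{eq0}) and (\ref{eq1}) hold with $\mathfrak b_l=b_{e_l}$ and $\mathfrak u_l=\ph_{e_l}E$.

\textbf{Step 2.} \textit{Consequences of (\ref{eq0}).}
Let $\f\in\mathfrak M^3$ and $F:=f_1f_2f_3$. By Lemma \ref{sub}(i), there is a function $\pi^\f$ on the vertices with
\[
\pi^\f(b)-\pi^\f(a)=\re\int\ph_{ab}\,(F/f_l)E^3
\]
for each edge $ab$ of type $l$ in $\Gamma_\f$.

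Fix a vertex $c_l$ in each ball, and let $a\in\mathsf B_l$ be a vertex. Computing through a common neighbor in $\mathsf B_{l+1}$ shows that $\pi^\f(a)-\pi^\f(c_l)$ depends on $\f$ only through $(f_l,F)$. Computing through $\mathsf B_{l-1}$ shows that it depends only on $(f_{l-1},F)$. So, keeping $F$ fixed, we may first replace $f_{l-1}$ by $1$ and then $f_l$ by $1$. It follows that
\[
\pi^\f(a)-\pi^\f(c_l)=\re\int\alpha_aFE^3,\qquad\alpha_a:=\ph_{c_lb}-\ph_{ab},
\]
where $b\in\mathsf B_{l+1}$ is a fixed vertex joined to $a$ and $c_l$ with label $1$.

Hence, for an edge $ab$ of type $l$ with label $f$, the formal function $\ph_{ab}-(\alpha_b-\alpha_a)f$ depends only on $l$ and $f$. Call it $\Lambda_l(f)$. Every triple of labels occurs on a regular triangle, so (\ref{eq0}) becomes
\[
\re\int\big(\Lambda_1(f_1)f_2f_3+f_1\Lambda_2(f_2)f_3+f_1f_2\Lambda_3(f_3)\big)E^3=0 .
\]
We are free to add to $\alpha_a$ a formal function depending only on the ball of $a$. We use this to arrange $\Lambda_1(1)=\Lambda_2(1)=0$.

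Taking $f_2=1$, and then $f_1=1$, shows that $\Lambda_1=\Lambda_2=:\Lambda$ and
\[
\re\int f\Lambda_3(f_3)E^3=-\re\int\Lambda(f)f_3E^3\qquad(f,f_3\in\mathfrak M).
\]
Substituting back gives $\Lambda(f_1f_2)=\Lambda(f_1)f_2+f_1\Lambda(f_2)$. Since $\ii^4=1$, we have $\Lambda(\ii)=0$. With $Y:=(\Lambda(x_1),\dots,\Lambda(x_n))$, we conclude that
\[
\Lambda(f)=Y\cdot\nabla f,\qquad\Lambda_3(f)E^3=\dv(YfE^3).
\]
Therefore $\Lambda_l(f)E=Y\cdot\nabla(fE)+\gamma_lfE$, where $\gamma_1=\gamma_2=Y\cdot x$ and $\gamma_3=\dv Y-2Y\cdot x$. The $\gamma_l$ sum to $\dv Y$. After modifying the $\alpha_a$ once more in the same way, we get
\begin{equation}\label{form}
\ph_eE=Y\cdot\nabla b_e+\big(\tfrac13\dv Y+\alpha_b-\alpha_a\big)b_e\qquad(e=ab).
\end{equation}

\textbf{Step 3.} \textit{Consequences of (\ref{eq1}).}
Fix $\f$, and put
\[
\mathfrak b_l:=f_lE,\qquad\mathfrak B:=\mathfrak b_1\mathfrak b_2\mathfrak b_3,\qquad J_l:=(\nabla\mathfrak b_l)\mathfrak b_{l+1}\mathfrak b_{l+2}-\tfrac13\nabla\mathfrak B .
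\]
Then $\sum J_l=0$. For a regular triangle $p_1p_2p_3$ of $\Gamma_\f$, formula (\ref{form}) and integration by parts give
\[
\Big(\int(\nabla\mathfrak b_l)\mathfrak b_{l+1}\mathfrak b_{l+2}\Big)'=\int\big((\nabla Y)J_l+\nabla(\alpha_{p_{l+1}}-\alpha_{p_l})\,\mathfrak B\big).
\]
For a vertex $a\in\mathsf B_l$, define
\[
\beta_a:=\re\int\Big(-\ii(\nabla\alpha_a)\mathfrak B-\frac\ii3(\nabla Y)(J_{l-1}-J_l)-\frac12(Ha)\mathfrak B\Big).
\]
By (\ref{nuN}), equation (\ref{eq1}) reads $\sum N_l\cdot\beta_{p_l}=0$. Lemma \ref{sub}(ii) now gives $\beta_a=\Omega^\f a+\tau^\f$ with $\Omega^\f$ skew-symmetric.

Choose $n+1$ affinely independent vertices in $\mathsf B_1$. There is a formal vector $Z$ such that $\alpha_a-\ii Z\cdot a$ is the same at all of them. Replace every $\alpha_a$ by $\alpha_a-\ii Z\cdot a$, and $H$ by $H-\nabla Z-(\nabla Z)^T$. This changes $\beta_a$ by a skew-symmetric linear function of $a$, so $\beta_a$ keeps the above form.

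Comparing the $n+1$ chosen vertices gives $\Omega^\f=-\frac12\re\int H\mathfrak B$. The left side is skew-symmetric and the right side is symmetric, so both vanish. As $\f$ is arbitrary, the new $H$ is zero, and $\beta_a$ does not depend on $a$.

In particular, for vertices $a\in\mathsf B_1$ and $b\in\mathsf B_2$,
\[
\re\Big(\ii\int\big(\nabla(\alpha_b-\alpha_a)\mathfrak B+(\nabla Y)J_1\big)\Big)=0 .
\]
The triples $(x_q,1,f)$ and $(1,x_q,f)$ have the same $\mathfrak B$, and their vectors $J_1$ differ by $fE^3$ times the $q$-th basis vector. Since $q$ and $f\in\mathfrak M$ are arbitrary, $\nabla Y=0$, so $Y$ is constant.

The constancy of $\beta_a$ then shows that $\nabla\alpha_a$ is independent of $a$. After subtracting a common formal function, the $\alpha_a$ are constants. Restoring $Z$ in (\ref{form}) and in $H$, we obtain (\ref{trivial}). \qed

\begin{thebibliography}{99}

\bibitem{BGVZ} A. O. Barvinsky, Yu. V. Gusev, V. V. Zhytnikov, G. A. Vilkovisky, \textit{Covariant perturbation theory (IV). Third order in the curvature}, arXiv:0911.1168.

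\bibitem{BGV} N. Berline, E. Getzler, M. Vergne, \textit{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem{CL} M. Ceki\'c, T. Lefeuvre, \textit{Generic injectivity of the X-ray transform}, arXiv:2107.05119.

\bibitem{CS} C. Croke, V. Sharafutdinov, \textit{Spectral rigidity of a compact negatively curved manifold}, Topology 37 (1998).

\bibitem{G} P. Gilkey, \textit{Invariance theory, the heat equation, and the Atiyah--Singer index theorem}, 2nd ed., CRC Press, 1995.

\bibitem{Go} C. Gordon, \textit{Isospectral deformations of metrics on spheres}, Invent. Math. 145 (2001).

\bibitem{GW} C. Gordon, E. Wilson, \textit{Isospectral deformations of compact solvmanifolds}, J. Differential Geom. 19 (1984).

\bibitem{GK} V. Guillemin, D. Kazhdan, \textit{Some inverse spectral results for negatively curved $2$-manifolds}, Topology 19 (1980).

\bibitem{HZ} H. Hezari, S. Zelditch, \textit{$C^\infty$ spectral rigidity of the ellipse}, Anal. PDE 5 (2012).

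\bibitem{KSW} R. Karplus, C. Sommerfield, E. Wichmann, \textit{Spectral representations in perturbation theory. I. Vertex function}, Phys. Rev. 111 (1958).

\bibitem{KLU} Y. Kurylev, M. Lassas, G. Uhlmann, \textit{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. 212 (2018).

\bibitem{K} R. Kuwabara, \textit{On the characterization of flat metrics by the spectrum}, Comment. Math. Helv. 55 (1980).

\bibitem{OPS} B. Osgood, R. Phillips, P. Sarnak, \textit{Compact isospectral sets of surfaces}, J. Funct. Anal. 80 (1988).

\bibitem{PSU} G. Paternain, M. Salo, G. Uhlmann, \textit{Spectral rigidity and invariant distributions on Anosov surfaces}, J. Differential Geom. 98 (2014).

\bibitem{T} S. Tanno, \textit{A characterization of the canonical spheres by the spectrum}, Math. Z. 175 (1980).

\bibitem{W} S. Wolpert, \textit{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. 109 (1979).

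\bibitem{Z} S. Zelditch, \textit{The inverse spectral problem}, Surveys in Differential Geometry IX, International Press, 2004.

\end{thebibliography}

\end{document}
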